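# Writing and reading vortex tangles in atomic Bose-Einstein condensates with one laser beam

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations show that the path of a stirring laser affects the isotropy of the vortex tangle which it leaves in a trapped condensate. We determine what the choice of path can achieve in the three-dimensional Gross-Pitaevskii equation. One sufficiently strong Gaussian beam, of fixed direction, width and intensity, can steer any state arbitrarily close to any other, in any given time. The only obstruction is parity along the beam. The approximation controls the vortex lines, their projected lengths and their evolution after the beam is removed. We also prove that column images along the same axis, taken after stirring, determine the three-dimensional wavefunction up to the symmetries of the problem. Both results fail without atomic interactions.

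## 1. Introduction

A standard way to create vortices in an atomic Bose-Einstein condensate (BEC) is to move a repulsive laser beam through it. Allen et al. (2013) compared two paths numerically, using the projected vortex lengths $L_x,L_y,L_z$. A circle led to vortices aligned with the beam, whereas a figure-eight produced a tangle which decayed isotropically. Allen et al. (2014) supported this finding with velocity statistics. The earlier paper also pointed to a difficulty of measurement: absorption images integrate out the depth of the cloud. Morris et al. (2026) avoid it by imaging a thin slice.

Here we consider all paths at once. We characterise the states which they can produce, and the information which the resulting column images contain.

## 2. Why is a single beam special?

Three lines of earlier work come closest to these questions.

- *Vortices of arbitrary topology.* Enciso & Peralta-Salas (2019) constructed solutions of the Gross-Pitaevskii equation (GPE) with arbitrarily complicated reconnections. Their initial state is designed for the purpose.
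- *Steering by potentials.* Small-time approximate controllability in $L^2$ is known for linear and logarithmic Schrödinger equations (Beauchard & Pozzoli 2024; Beauchard, Carles & Pozzoli 2025). For polynomial nonlinearities, Nersesyan (2026a,b) proved approximate controllability between nowhere vanishing states on tori, and global exact controllability on the circle. In all these results the controls act on every coordinate.
- *Recovery of the wavefunction.* Ziv et al. (2022) reconstructed two-dimensional vortex states numerically. Pineau, Ramos & Taylor (2026) proved uniqueness results from the modulus of a solution, with no coordinate integrated out.

In the units of a spherical harmonic trap, the GPE is
$$i\partial_t\psi=\big(h_x+h_y+h_z+g|\psi|^2+W(t,x,y)\big)\psi,\qquad h_x=\tfrac12(-\partial_x^2+x^2),\tag{1}$$
with $g>0$. A beam of height $A$ and width $d$ following a path $q(t)\in\mathbb R^2$ gives
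$$W=A\,U\big((x,y)-q(t)\big),\qquad U=e^{-(x^2+y^2)/d^2},$$
for $0\le t\le T$, and $W=0$ afterwards. The numbers $g$ and $d$ are arbitrary and fixed. A *state* is a Schwartz function with $L^2$ norm $\|\psi\|=1$.

Two symmetries hold for every path. One is the reflection $z\to-z$. The other displaces the cloud in $z$ and $p_z$ along a classical orbit of the trap (Dobson 1994). By the latter we may take initial states to be *centred*, meaning $\langle z\rangle=\langle p_z\rangle=0$.

The beam exerts no force along $z$. If $g$ were zero, the stirred ground state would keep the form $v(t,x,y)e^{-z^2/2}$, so every vortex would be straight and $L_x=L_y=0$. Column images of a product state would say nothing about its axial factor. The interaction therefore cannot be treated as a perturbation. *Can it make up for the missing direction?* The following theorems show that it can.

**Theorem 1 (writing).** *Let $\psi_0$ be a centred state. Let $\phi_0$ be any state, required to have the same parity in $z$ if $\psi_0$ is even or odd. Let $\phi(t)$ be its evolution with $W=0$. For all $T,T',\varepsilon>0$, $m\in\mathbb N$ and every ball $\mathbb B$, there is $A_0$ with the following property. For each $A\ge A_0$ there is a smooth path for which the solution starting at $\psi_0$ satisfies*
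$$\|\psi(T+t)-\phi(t)\|+\|\psi(T+t)-\phi(t)\|_{C^m(\mathbb B)}<\varepsilon,\qquad 0\le t\le T'.$$

The parity condition is necessary, because (1) conserves parity.

**Theorem 2 (reading).** *Fix $T>0$. Suppose that two centred states $\psi_0,\tilde\psi_0$ give the same column density $\int|\psi(T)|^2dz$ for every height and every smooth path. Then $\tilde\psi_0(x,y,z)=e^{i\alpha}\psi_0(x,y,\pm z)$ for some constant $\alpha$ and one choice of sign.*

The column images thus determine the vortex lines, up to reflection and the axial position of the centre of mass.

## 3. Stirring along one axis, what is possible?

We divide the argument into three stages.

(i) The transverse motion. *Which operations does the beam provide?*

(ii) The depth information. *Can these operations tell one height $z$ from another?*

(iii) The tangle and its evolution. *How is an axial force produced, and what remains after stirring?*

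Fix an integer $k\ge m+2$. Let $\Sigma^k$ have the norm $\|\psi\|_k=\|(h_x+h_y+h_z)^{k/2}\psi\|$. It is an algebra and embeds in $C^m$. Equation (1) is globally well posed in every such space when $W$ is locally bounded and smooth in space, with bounded spatial derivatives of each order at least two (Carles 2011). In particular, Schwartz data stay Schwartz.

We call a map a *limit* of a family of maps if members of the family approximate it arbitrarily well in $\Sigma^k$ on every finite set of data.

### (i) The transverse motion

We use the classical averaging principle in the following form.

**Lemma 1.** *Let $Y_n(t,\cdot)$ and $Y(t,\cdot)$ be vector fields on $\Sigma^k$, bounded and Lipschitz on bounded sets, uniformly in $n$ and $t$. Suppose $\int_0^tY_n(s,v)\,ds\to\int_0^tY(s,v)\,ds$ for all $t,v$. Then solutions of $\dot v=Y_n$ converge to the solution of $\dot v=Y$ with the same datum, uniformly on compact intervals where the latter exists.*

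*Proof.* Approximating the limiting solution $v(s)$ by step functions shows that $\int_0^t(Y_n-Y)(s,v(s))\,ds\to0$ uniformly. Apply Gronwall's inequality. ∎

We apply this in the interaction picture. In particular, nonlinear solutions converge if the linear propagators converge strongly and are uniformly bounded together with their inverses.

A fast beam paints a time-averaged potential (Henderson et al. 2009). Call $W$ *painted* if it is piecewise constant in time and is a finite sum $\sum A_jU(\cdot-q_j)$ with $A_j\ge0$.

**Lemma 2.** *(a) A painted flow is a limit of beam flows of the same duration and any fixed height $A\ge\max_t\sum A_j$.*

*(b) Let $W=c_1(t)x^2+c_2(t)y^2+w(t,x,y)$ be real, with $c_j$ continuous and $w$ continuous in $t$ with Schwartz values. Its flow is a limit of painted flows of the same duration.*

*Proof.* (a) Let the beam stay at $q_j$ for a fraction $A_j/A$ of each short cycle. It spends the rest of the cycle at a point which recedes to infinity. Smooth the jumps over a vanishing fraction of the time and use Lemma 1.

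(b) Cut $W$ off smoothly at radius $R$. Uniformly in $R$, its gradient grows at most linearly and its higher derivatives are bounded. Commuting the linear equation with coordinates and derivatives therefore bounds the propagators uniformly on $\Sigma^k$. By Duhamel's formula they converge on Schwartz data, hence strongly.

We may thus assume that $W$ is Schwartz. By Lemma 1 we may also take it piecewise constant in time, with compactly supported Fourier transform. Then $W=U*\mu$ with $\mu$ real and Schwartz. Add a constant to $\mu$ which makes it positive and changes the final phase by a multiple of $2\pi$. Truncated Riemann sums of the convolution are painted. They converge locally uniformly and boundedly with all derivatives, so Lemma 1 applies. ∎

Call a map *instant* if it is a limit of painted flows of arbitrarily short duration. This adapts a notion of Beauchard & Pozzoli (2024). Limits of instant maps are instant. So are compositions: choose the second flow first and use its continuity.

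Call a bounded linear or cubic vector field instant if its forward flow is instant wherever it exists. By Lemma 1, such fields are closed under positive combinations (alternate them rapidly) and uniformly bounded pointwise limits. They are also closed under conjugation by instant linear maps with instant inverses.

*Scaling.* Following Castin & Dum (1996), put
$$\psi=(b_1b_2)^{-1/2}\exp\Big(\frac{i\dot b_1x^2}{2b_1}+\frac{i\dot b_2y^2}{2b_2}\Big)\,v\Big(t,\frac x{b_1},\frac y{b_2},z\Big).$$
Here the $b_j(t)>0$ are smooth and equal to $1$ near both ends of the time interval, so that $\psi=v$ there. With $(x_1,x_2)=(x,y)$ and $w$ real and Schwartz, choose
$$W=\tfrac12\sum_j\big(b_j^{-4}-\ddot b_j/b_j-1\big)x_j^2+w(x/b_1,y/b_2).$$
Writing $a_j=1/b_j$, equation (1) becomes exactly
$$i\partial_tv=\big(h_z+a_1^2h_x+a_2^2h_y+g\,a_1a_2|v|^2+w\big)v.\tag{2}$$
By Lemma 1 we may pass to arbitrary constants $a_j\ge0$. This gives four operations.

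- With $a_j=0$ and $w=0$ we obtain the *wait* $e^{-i\tau h_z}$, in time $\tau$.
- With $a_j=0$ and the potential $w/\tau$ applied for a time $\tau\to0$, the phase $e^{-iw}$ is instant.
- With $a_1^2=\theta/\tau$ and $a_2=w=0$, the *rotation* $e^{-i\theta h_x}$ is instant. So is $e^{-i\theta h_y}$. Periodicity gives both signs of $\theta$.
- With $a_1^2=a_2^2=s/\tau$ and $w=0$, the flow of $i\partial_sv=(h_x+h_y+g|v|^2)v$ is instant. Undo the rotation after each short step and use Lemma 1. It follows that the field $-i|v|^2v$ is instant.

*Mixing the modes.* The next lemma uses resonant selection of transitions, familiar from linear quantum control (Boscain et al. 2012).

Let $\mathcal G$ be a set of $L^2$ isometries, bounded on $\Sigma^k$, which is closed under products and strong limits of sequences. Let $\mathfrak g$ consist of the symmetric operators $B$, bounded on $\Sigma^k$, with $e^{isB}\in\mathcal G$ for all real $s$. By the product formulas for bounded operators, $\mathfrak g$ is a real Lie algebra under $i[\cdot,\cdot]$. It is closed under strong limits and under conjugation by its own exponentials.

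**Lemma 3.** *Suppose $\mathfrak g$ contains multiplication by all real Schwartz functions of one or two coordinates, and is invariant under conjugation by the rotations in each. Then it contains every symmetric finite-rank operator in those coordinates with Schwartz range. For one coordinate, on the even or the odd subspace, even multipliers suffice.*

*Proof.* Let $\Lambda$ be diagonal in the Hermite basis, and suppose conjugation by $e^{is\Lambda}$ preserves $\mathfrak g$. For $B\in\mathfrak g$, the strong limit
$$\lim_{S\to\infty}\frac2S\int_0^S\cos(\nu s+\alpha)\,e^{is\Lambda}Be^{-is\Lambda}\,ds$$
lies in $\mathfrak g$. This filter keeps only matrix elements between eigenvalues differing by $\nu$. For $\nu>0$ it gives them an adjustable phase.

In one coordinate $\xi$, filter $e^{-\xi^2}$ with $\Lambda=h_\xi$ and $\nu=0$. This gives the diagonal operator $D$ with entries $d_n=2^{-1/2}4^{-n}\binom{2n}n$. Its gaps $d_n-d_{n+1}=d_n/(2n+2)$ decrease strictly.

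Take $p=1$, or $p=2$ on a parity subspace. Use as multiplier the product of the Hermite functions of orders $n$ and $n+p$. Filter it with $(h_\xi,p)$ and then with $(D,d_n-d_{n+p})$. This isolates $e^{i\alpha}|n\rangle\langle n+p|+\text{h.c.}$

In two coordinates, multipliers of $x$ or $y$ alone are strong limits of the given ones, so the above applies to each. Filter a product multiplier with $(h_x+\sqrt2h_y,1+\sqrt2)$, then with $(D_x,d_0-d_1)$ and $(D_y,d_0-d_1)$. This isolates the transition $|0,0\rangle\leftrightarrow|1,1\rangle$. Conjugation by one-coordinate unitaries gives every transition which changes both indices.

In each case the transitions connect the basis, so they generate all finite traceless Hermitian matrices. Any trace can be compensated on a basis vector whose index tends to infinity. A further limit gives all Schwartz ranges. ∎

Write $h=h_z$ and $\psi=\sum_{j\ge0}u_j(z)e_j(x,y)$, where the *modes* $e_j$ are the Hermite products in order of energy. Then
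$$\|\psi\|_k^2\asymp\sum_j\big((1+j)^{k/2}\|u_j\|^2+\|u_j\|_k^2\big).$$
By Lemma 3, every unitary matrix acting on finitely many modes is instant. Hence so is every diagonal unitary.

For $N\ge1$, let $S_N$ fix $e_j$ for $j<N$ and send $e_j$ to $e_{2j}$ for $j\ge N$. It is bounded on $\Sigma^k$ uniformly in $N$. It is instant, being a strong limit of finite permutations $\pi$ with $\pi(j)\le2j$. It leaves infinitely many modes empty.

*Nonlinear gates.* Average the field $-i|v|^2v$ over the compact group of diagonal unitaries. The result is the instant field
$$\dot u_j=-i\sum_lc_{jl}|u_l|^2u_j,\qquad c_{jl}=(2-\delta_{jl})\int e_j^2e_l^2\,dx\,dy.$$
Since $\|e_j\|_\infty\to0$, the $c_{jl}$ are bounded and tend to zero as $\max(j,l)\to\infty$.

Conjugate by finite permutations which fix $0$ and send each other index to infinity. The resulting cubic fields are uniformly bounded on bounded sets of $\Sigma^k$. They converge on data with finitely many modes, hence everywhere, and only $c_{00}$ survives. Thus the *Kerr gate*
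$$u_0\mapsto e^{-is|u_0|^2}u_0,\qquad s\ge0,\tag{3}$$
is instant, with all other modes unchanged.

Now apply its field to the combination $u_0+\eta u_1$ and average over the phase of $u_1$. This gives the instant gate
$$u_0\mapsto e^{-is(|u_0|^2+2\eta^2|u_1|^2)}u_0,\qquad u_1\mapsto e^{-is(2\eta^2|u_0|^2+\eta^4|u_1|^2)}u_1.\tag{4}$$
Both gates can act on any modes. The idea of combining mixers with Kerr gates comes from quantum optics (Lloyd & Braunstein 1999). The use of a nonlinearity to spread a restricted control goes back, for additive forcing, to Agrachev & Sarychev (2005).

*Removing modes from the cloud.* Let $Q_Rf=e^{iRy}f(x-R,y)$. For a finite set $I$ of modes, Lemma 3 makes
$$P_R=\exp\Big[\frac\pi2\sum_{j\in I}\big(|Q_Re_j\rangle\langle e_j|-|e_j\rangle\langle Q_Re_j|\big)\Big]$$
instant. The overlap of $Q_Re_j$ with a fixed Schwartz function is $O(R^{-\infty})$, while its norms grow polynomially. Hence, if $\zeta$ is the part of a Schwartz function $\psi'+\zeta$ lying in the modes $I$,
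$$P_R(\psi'+\zeta)=\psi'+Q_R\zeta+O(R^{-\infty})\quad\text{in every }\Sigma^l.\tag{5}$$

A *programme* is a finite sequence of waits and the instant maps above. Suppose its waits total $T$ and it ends with a wait of positive length. Then it is a limit of painted flows of duration exactly $T$, because the last wait can absorb the small durations of the other steps. Transverse unitaries commute with waits, so they may also be appended.

### (ii) The depth information

We treat one centred state, or two subjected to the same programme. A *profile* $u_j$ is then a function on $\Omega$, which is one real line or the disjoint union of two. Let $f_j$ be the initial profiles, and apply some $S_N$.

Let $\mathcal D_t$ be the set of profiles $\gamma$ for which some programme of matrices, Kerr gates and waits totalling $t$ leaves $c\gamma$ in a mode, with $c\ne0$.

Such a programme uses finitely many $f_j$. It can equally be run on small copies $\delta f_j$, split off into empty modes, if its Kerr parameters are multiplied by $\delta^{-2}$. Two programmes can therefore run side by side, and a matrix can superpose their outputs. So $\mathcal D_t$ is a vector space.

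Let $\mathcal A_t$ be its closure in the Schwartz topology. Clearly $e^{-i(t-s)h}\mathcal A_s\subset\mathcal A_t$ for $s\le t$. Differentiating (3) at $s=0$ and polarising gives
$$F,G,H\in\mathcal A_t\ \Longrightarrow\ \bar FGH\in\mathcal A_t.\tag{6}$$
Let $M$ be a real-valued polynomial in such products $\bar FG$. By polynomial approximation, $\mathcal A_t$ is invariant under multiplication by $\Phi(M)$ for every smooth $\Phi$.

Let $\mathcal F$ be the span of the solutions $e^{-ith}[\Phi(|f_j|^2)f_j]$, with $\Phi$ smooth and zero near $0$. Each $F\in\mathcal F$ has $F(t)\in\mathcal A_t$. Its datum has compact support, so by Mehler's formula it is real-analytic on $(0,\pi)\times\Omega$. On each line $\mathcal F$ has infinite dimension, and each $f_j$ is an $L^2$ limit of these data.

Choose $F_0\in\mathcal F$ which is non-zero on the first line, and put $\rho=|F_0|^2$. Fix $0<t_0<\min(T,\pi)$. By Sard's theorem there is $z_0$ on the first line such that $\rho(t_0,z_0)$ is a positive regular value of $\rho(t_0,\cdot)$ on $\Omega$.

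The function $\rho$ decays at infinity, locally uniformly in $t$. So for $(t,z)$ in a small disc $O$ about $(t_0,z_0)$, the other solutions $z'$ of $\rho(t,z')=\rho(t,z)$ form finitely many analytic branches $\kappa(t,z)$. On $O$ we have $\rho_z\neq0$ and $\kappa_z\ne0$. Call a branch a *twin* if
$$\bar FG(t,z)=\bar FG(t,\kappa(t,z))\quad\text{on }O\text{ for all }F,G\in\mathcal F.$$

**Lemma 4.** *(a) A twin has the form $\kappa=\sigma z$ with $\sigma=\pm1$. Moreover $f_j(z)=\lambda_0\tilde f_j(\sigma z)$ for all $j$, where $|\lambda_0|=1$ and $\tilde f_j$ is the initial profile on the line containing $\kappa$.*

*(b) There are $t_1<T$ and an open interval $J$ in the first line with the following property. Every function in $C_c^\infty(J)$ extends to an element of $\mathcal A_{t_1}$ supported in $J$ and its twin images.*

*Proof.* (a) Put $\lambda=F_0(t,z)/F_0(t,\kappa)$. Then $|\lambda|=1$ and $F(t,z)=\lambda F(t,\kappa)$ for all $F\in\mathcal F$. Substitution in $iF_t=hF$ gives
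$$\tfrac12\lambda(\kappa_z^2-1)F''+\big(i\lambda\kappa_t+\lambda_z\kappa_z+\tfrac12\lambda\kappa_{zz}\big)F'+\big(i\lambda_t+\tfrac12\lambda_{zz}+\tfrac12(\kappa^2-z^2)\lambda\big)F=0,$$
with $F,F',F''$ evaluated at $(t,\kappa)$.

At fixed $t$ this is a linear ordinary differential equation. By analyticity it has infinitely many independent solutions on every interval, so its coefficients vanish. Hence $\kappa=\sigma z+c(t)$ and $\lambda_z=-i\sigma\dot c\lambda$. At fixed $t$, analytic continuation now gives
$$F(t,z)=\lambda_0e^{-i\sigma\dot cz}F(t,\sigma z+c)\quad\text{for all real }z.$$
By density this holds for every $e^{-ith}f_j$. The operator $e^{-ith}$ keeps states centred, so comparing $\langle z\rangle$ and $\langle p_z\rangle$ gives $c=\dot c=0$. It also commutes with reflection, which proves (a).

(b) For each branch which is not a twin, choose a pair $F,G$ violating the twin identity. By analyticity each violation occurs on a dense open subset of $O$. Choose $(t_1,z_1)$ in all these sets, with $t_1<T$. At time $t_1$, sum over the chosen pairs to define
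$$M(z)=\sum|\bar FG(z)-\bar FG(z_1)|^2.$$
This vanishes at $z_1$ and is positive at its non-twin images. For a small interval $J\ni z_1$, some $\Phi(M)$ therefore equals $1$ on $J$ and $0$ on the non-twin images of $J$.

On $J$ the function $\rho$ is a coordinate and $F_0\ne0$. The elements $\Phi(M)\Psi(\rho)F_0$, with $\Psi\in C_c^\infty(\rho(J))$, give the required extensions. ∎

*Proof of Theorem 2.* Take two lines, one for each state. The column density is continuous from $L^2$ to $L^1$. By Lemma 2, the two states therefore give equal column densities after any programme whose waits total less than $T$, completed by a final wait.

Append $P_R$ with $I=\{j\}$. By (5), the column mass within distance $R/2$ of $(R,0)$ tends to $\|u_j\|^2$. So every element of $\mathcal D_{t_1}$, and hence of $\mathcal A_{t_1}$, has equal norms on the two lines. By Lemma 4(b) there must be a twin on the second line. Lemma 4(a) gives the conclusion. ∎

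From now on there is one state. Let $X$ be the space of even Schwartz functions if $\psi_0$ is even in $z$, of odd ones if it is odd, and of all Schwartz functions otherwise. Fix $t_2$ with $t_1<t_2<\min(T,t_1+\pi)$.

**Lemma 5.** *$\mathcal A_t=X$ for all $t\ge t_2$.*

*Proof.* Programmes conserve parity, so $\mathcal A_t\subset X$. By Lemma 4(a), the only possible twin is $-z$, and it requires $\psi_0$ to have a parity. Thus $\mathcal A_{t_1}$ contains every $b\in C_c^\infty(J)$, or every $b(z)\pm b(-z)$ in the parity cases.

Put $\tau=t_2-t_1$ and let $b$ concentrate at $y\in J$. By Mehler's formula, $e^{-iz^2\cot\tau/2}e^{-i\tau h}b$ tends to a non-zero multiple of $e^{-ipz}$, where $p=y/\sin\tau$. The convergence is locally uniform and bounded, with all derivatives.

The quadratic phase cancels in $\bar FG$. By (6), $\mathcal A_{t_2}$ is therefore invariant under multiplication by
$$e^{i(p-p')z},\qquad\cos pz\cos p'z,\qquad\text{or}\qquad\sin pz\sin p'z,$$
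in the general, even and odd cases respectively, for all $p,p'$ in an interval.

In the parity cases, equal frequencies $(p+p')/2$ give the multiplier $\cos(p+p')z$, and subtraction gives $\cos(p-p')z$. Products then give all $e^{ipz}$, or all $\cos pz$. Fourier integration gives all Schwartz multipliers, or all even ones.

The same limits supply elements of $\mathcal A_{t_2}$ which do not vanish at any given point. The exception is the origin in the odd case, where they have a simple zero. A partition of unity, even in the parity cases, now shows that $\mathcal A_{t_2}$ contains every compactly supported element of $X$. So $\mathcal A_{t_2}=X$. Waiting maps $X$ onto itself. ∎

### (iii) The tangle and its evolution

*Axial kicks.* Call the modes $j<N$ *active*. A *kick* is the map $u_j\mapsto e^{-i|\gamma|^2}u_j$ on one active mode, with $\gamma\in X$. Consider a finite sequence of waits, matrices on the active modes, and kicks made after time $t_2$. It can be implemented as follows.

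For a kick at time $t$, Lemma 5 gives $\gamma'\in\mathcal D_t$ as close to $\gamma$ as we wish. At time zero, split off separate copies $\delta f_j$ for each kick. Use them to prepare $c\gamma'$ in an auxiliary mode by time $t$. Then apply (4) to the pair $(c\gamma',u_j)$ with $s=1/(2\eta^2|c|^2)$. This multiplies $u_j$ by
$$\exp\Big(-i|\gamma'|^2-\frac{i\eta^2|u_j|^2}{2|c|^2}\Big).$$

Choose first the profiles $\gamma'$, then $\delta$, and then the parameters $\eta$. The active modes follow the given sequence with arbitrarily small error in $\Sigma^k$. The finitely many auxiliary modes acquire large phases, but their total mass is $O(\delta^2)$ for every $\eta$.

**Lemma 6.** *Kicks, matrices and waits of arbitrarily small total length take any unit vector of $X^N$ arbitrarily close, in $\Sigma^k$, to any other.*

*Proof.* Let $\mathcal G$ consist of the bounded linear maps which are limits of such sequences with vanishing waiting time. It contains the lenses $K_\alpha=e^{-i\alpha z^2/2}$ with $\alpha\ge0$. To see this, take $\gamma$ to be a cut-off multiple of $z$ or of $\sqrt{1+z^2}$, and remove any constant phase by a matrix.

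Multiplying the corresponding $2\times2$ symplectic matrices shows that, up to a phase,
$$e^{-i\theta h}=K_\alpha e^{-i\tau h}K_\beta e^{-i\tau h}K_\alpha,\qquad\alpha=\cot\tau-\cot\frac\theta2,\quad\beta=2\cot\tau-\frac{\sin\theta}{\sin^2\tau}.$$
For $\pi<\theta<2\pi$ and small $\tau>0$, both $\alpha$ and $\beta$ are positive. So $\mathcal G$ contains these rotations and, by composition, all rotations.

Let $\mathcal C$ be the cone of symmetric operators $B$, bounded on $\Sigma^k$, with $e^{-isB}\in\mathcal G$ for $s\ge0$. It is convex and closed under strong limits. Let $V=|\gamma|^2$ act on mode $j$. Then $\mathcal C$ contains $V_\theta=e^{i\theta h}Ve^{-i\theta h}$ and $\bar V=\int_0^{2\pi}V_\theta\,d\theta$.

The operator $\bar V$ is diagonal, so $e^{-is\bar V}$ tends strongly to the identity along some sequence $s\to\infty$. Hence $-\bar V\in\mathcal C$, and
$$-V=\lim_{\eta\downarrow0}\frac1\eta\Big(-\bar V+\int_\eta^{2\pi}V_\theta\,d\theta\Big)\in\mathcal C.$$

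Thus $V\in\mathfrak g$. By polarisation, $\mathfrak g$ contains $\operatorname{Re}(\bar\gamma_1\gamma_2)$ for all $\gamma_1,\gamma_2\in X$. In the general, even and odd cases this includes, respectively, all real test functions, all even ones, and all even ones vanishing at $0$. Constants and strong limits remove the last restriction.

Lemma 3 now applies to each mode separately. Rotate each $u_j$ onto a multiple of one fixed function in $X$. Redistribute the masses by a matrix, and rotate each profile onto its target. ∎

*Proof of Theorem 1.* Choose $N$ so that the parts of $\psi_0$ and $\phi_0$ in the modes $j\ge N$ are small in $\Sigma^k$. Apply $S_N$, which keeps the tail of $\psi_0$ small, and wait until $t_2$. Use Lemma 6 to approach the active part of $e^{i(T-t_2)h}\phi_0$, rescaled to the active mass. Then wait until $T$.

Implementing the kicks as above gives a programme which ends at a Schwartz function $\psi'+\zeta$. Here $\zeta$ is the part in the auxiliary modes, and both $\|\psi'-\phi_0\|_k$ and $\|\zeta\|$ are as small as we wish. Apply $P_R$ to these modes and call the result $\psi_R$.

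Let $\psi_R(t),\psi'(t),\zeta(t)$ solve (1) with $W=0$ and these data. Displace $\zeta(t)$ along the classical circular orbit $(R\cos t,R\sin t)$. This gives an exact solution $\zeta_R(t)$ with datum $Q_R\zeta$. The functions $\psi'(t)$ and $\zeta(t)$ are Schwartz, uniformly on $[0,T']$. So the cubic cross terms between $\psi'(t)$ and $\zeta_R(t)$ are $O(R^{-\infty})$ in $L^2$.

Put $E=\psi_R(t)-\psi'(t)-\zeta_R(t)$. As long as $\|E\|_\infty\le1$, all three solutions are bounded in $L^\infty$ independently of $R$. Then (5) and Gronwall's inequality give $\|E\|=O(R^{-\infty})$. The standard estimate $\||u|^2u\|_{2k}\le C\|u\|_\infty^2\|u\|_{2k}$ gives $\|E\|_{2k}=O(R^{2k})$. Therefore
$$\|E\|_k^2\le\|E\|\,\|E\|_{2k}=O(R^{-\infty}).$$
For large $R$ this keeps $\|E\|_\infty<1$, so the estimates hold on all of $[0,T']$.

Now $\zeta_R(t)$ has norm $\|\zeta\|$ and tends to zero in $C^m(\mathbb B)$, uniformly in $t$. Also $\psi'(t)$ is close to $\phi(t)$ in $\Sigma^k$. Fix $R$ large, and approximate $\psi_R$ in $\Sigma^k$ by a painted flow of duration $T$. Lemma 2(a) supplies $A_0$ and the path. Continuous dependence on the data completes the proof. ∎

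*Vortex lengths and isotropy.* Let $\mathbb B$ be centred at the origin. Put $L_x=\int|dx|$ along the zero set in $\mathbb B$, and define $L_y,L_z$ likewise. Call a time *regular* if $0$ is a regular value of $\phi(t)$ on the closed ball and on its boundary.

**Corollary.** *Starting from the ground state, and in any time $T$, a sufficiently strong beam can do each of the following.*

*(a) It can produce, as the whole vortex set in $\mathbb B$, any smooth link in the open upper half-ball together with its mirror image, up to an arbitrarily small $C^1$ deformation.*

*(b) It can make $(L_x,L_y,L_z)$ arbitrarily close to any triple of non-negative numbers.*

*(c) It can produce a tangle containing any given link type whose three projected lengths agree to any given accuracy, throughout any given compact set of regular times of the target.*

*From a centred state with no parity, any smooth link in $\mathbb B$ can be produced alone.*

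*Proof.* A link in an open convex set bounds a Seifert surface there. It is therefore the regular zero set of a smooth complex function equal to $1$ outside a compact subset: let the phase wind by $2\pi$ across a thin collar of the surface. Extend by reflection if necessary, multiply by a Gaussian and normalise to obtain $\phi_0$.

By the implicit function theorem, regular zero sets and their projected lengths vary continuously under $C^1$ perturbations. Theorem 1 then gives (a) and the last statement. For (b), use thin loops elongated along the three axes.

For (c), place the link in one chamber of the reflection group of the cube, and extend by that group. The solution $\phi(t)$ keeps this symmetry, so its three projected lengths are equal at every regular time. ∎

*The choice of norm.* The atoms in $\zeta$ carry little mass, but may carry much energy. In general this cannot be avoided.

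**Proposition.** *For $T<\pi$ and any $\psi_0$, Theorem 1 is false if the error is measured in the energy norm $\|\cdot\|_1$.*

*Proof.* Let $Z=\langle z^2\rangle^{1/2}$. Since $W$ does not depend on $z$, the virial identity and the Cauchy-Schwarz inequality give
$$Z(\ddot Z+Z)=\langle p_z^2\rangle-\dot Z^2+\frac g2\int|\psi|^4\ge0.$$
Integrating $(\ddot Z+Z)\sin t$ over $[0,T]$ shows that every path obeys
$$\dot Z(T)\sin T\ge Z(T)\cos T-Z(0).$$
Both $Z$ and $\dot Z=\operatorname{Re}\langle zp_z\rangle/Z$ are continuous functions of the state in the energy norm. Multiplying a target by $e^{-i\alpha z^2/2}$ preserves its parity and $Z$, but lowers $\dot Z$ by $\alpha Z$. For large $\alpha$ the inequality fails. ∎

## 4. Summary

The circle and the figure-eight are two instances of a general freedom. By choosing the path of one beam, any state allowed by parity can be approached, together with its vortex lines and any finite stretch of its later evolution. The same operations make the whole wavefunction accessible to column images along the beam. In both cases the interaction between atoms supplies the direction which the beam lacks.

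These are theorems about the GPE. They give no bounds on the height or speed of the beam, and for stirring times below half a trap period they cannot be extended to the energy norm. The reading theorem proves uniqueness but not stability, and it assumes that the state can be prepared repeatedly. What can be achieved within given experimental limits remains open.

## References

Agrachev, A. A. & Sarychev, A. V. 2005 *J. Math. Fluid Mech.* **7**, 108.

Allen, A. J., Parker, N. G., Proukakis, N. P. & Barenghi, C. F. 2013 Quantum turbulence in atomic Bose-Einstein condensates. arXiv:1302.7176.

Allen, A. J., Parker, N. G., Proukakis, N. P. & Barenghi, C. F. 2014 Isotropic vortex tangles in trapped atomic Bose-Einstein condensates via laser stirring. arXiv:1401.7257.

Beauchard, K., Carles, R. & Pozzoli, E. 2025 arXiv:2510.14461.

Beauchard, K. & Pozzoli, E. 2024 arXiv:2410.02383.

Boscain, U., Caponigro, M., Chambrion, T. & Sigalotti, M. 2012 *Commun. Math. Phys.* **311**, 423.

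Carles, R. 2011 *Commun. Math. Sci.* **9**, 937.

Castin, Y. & Dum, R. 1996 *Phys. Rev. Lett.* **77**, 5315.

Dobson, J. F. 1994 *Phys. Rev. Lett.* **73**, 2244.

Enciso, A. & Peralta-Salas, D. 2019 arXiv:1905.02467.

Henderson, K., Ryu, C., MacCormick, C. & Boshier, M. G. 2009 *New J. Phys.* **11**, 043030.

Lloyd, S. & Braunstein, S. L. 1999 *Phys. Rev. Lett.* **82**, 1784.

Morris, S. J. et al. 2026 arXiv:2604.28191.

Nersesyan, V. 2026a arXiv:2611.29569; 2026b arXiv:2611.29575.

Pineau, B., Ramos, J. P. G. & Taylor, M. A. 2026 arXiv:2609.30511.

Ziv, R. et al. 2022 arXiv:2211.11668.
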